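\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{exam}[prop]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bfG}{\mathbf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
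\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ra}{\rightarrow}

\title[Density of rational points on K3 surfaces]{Density of rational points on K3 surfaces of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Rational points on a variety $X$ over a field $k$ are {\em potentially dense} if $X(k')$ is Zariski dense for some finite extension $k'/k$. This is expected for every K3 surface over a number field. The main positive results concern:
\begin{itemize}
\item K3 surfaces with an elliptic fibration \cite{HaT,BoT};
\item K3 surfaces with infinite automorphism group \cite{BoT};
\item some K3 surfaces of geometric Picard rank one over function fields of complex curves \cite{HT08}.
\end{itemize}
The first two require geometric Picard rank at least two, and the third does not apply over number fields.

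Hassett and Tschinkel \cite{HT17} asked whether existence and density of rational points pass from a K3 surface to its Fourier--Mukai partners. Their examples of small Picard rank show why the density part is hard even to test. In \cite[\S 2.3]{HT17}, one partner has infinitely many automorphisms. The other has finitely many and is not elliptic, and its potential density is left open. Behind this lie two basic problems.

\begin{ques}[{\cite[Question 2]{vL}}]\label{ques:one}
Is there a K3 surface over a number field, of geometric Picard rank one, whose rational points are potentially dense?
\end{ques}

\begin{ques}\label{ques:two}
Is there such a surface of higher Picard rank which, geometrically, has finite automorphism group and no elliptic fibration?
\end{ques}

Question~\ref{ques:one} is also raised in \cite{Ell}. Surfaces of rank one with infinitely many rational points were found by van Luijk \cite{vL} and Mart\'inez-Mar\'in \cite{MM}; the points they construct lie on a curve. An example of degree $22$ with dense rational points was announced in the preprint \cite{Kar}, which is not used here, but the problem has continued to be listed as open, recently in \cite{Gong}. For holomorphic symplectic fourfolds, rank one examples are due to Amerik and Voisin \cite{AV}.

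We answer both questions affirmatively. Let $f$ be a ternary cubic form and $q=(q_1,q_2,q_3)$ a triple of ternary quadratic forms. Regard $b=(f,q)$ as a point of $\bA^{28}$, and consider the double plane
$$X_b:\quad w^2=f\big(q_1(x),q_2(x),q_3(x)\big).$$
The smooth $X_b$ fill out a ten-dimensional locus in the moduli space of K3 surfaces of degree two.

\begin{theo}\label{theo:main}
There exist K3 surfaces over number fields, of geometric Picard rank one, whose rational points are Zariski dense.

More precisely, fix one of the following conditions:
\begin{enumerate}
\item $X_b$ has Picard rank one over $\Qbar$;
\item over $\Qbar$, the surface $X_b$ has Picard rank two, finite automorphism group, and no genus one fibration.
\end{enumerate}
Then the points $b\in\bA^{28}(\Qbar)$ such that $X_b$ is smooth, satisfies this condition, and has potentially dense rational points are Zariski dense in $\bA^{28}$.
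\end{theo}

The starting observation is elementary. A tangent line to the cubic $E=\{f=0\}$ pulls back under $q$ to a conic tangent to the branch sextic at four points, and hence to a curve of geometric genus one on $X_b$. So $X_b$ is dominated by a genus one fibration $S_b\ra E$ whose {\em base also has genus one}. Nevertheless the very general $X_b$ has Picard rank one. A single section of $S_b\ra E$ implies potential density. Acquiring a section imposes eight conditions on our ten moduli, and we show that these can be met without creating divisor classes on $X_b$.

We find sections using Green's density criterion for Noether--Lefschetz loci \cite{CHM}, \cite[\S 5.3.4]{Voisin}; see \cite{Cox} for the density of such loci among all Jacobian elliptic surfaces over $\bP^1$. Producing sections from Hodge classes of odd degree is modeled on the treatment of quadric bundles in \cite{HPT}. We control the Picard rank with the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BaT}, in the spirit of \cite{BKU,KU}. The proof does not give explicit coefficients or an explicit number field.

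Section~\ref{sect:gen} constructs $S_b$. Section~\ref{sect:ex} deduces properties of the whole family from its Fermat and Hesse members, and Section~\ref{sect:mon} treats monodromy. The complex version of Theorem~\ref{theo:main} is proved in Section~\ref{sect:NL}, and we pass to number fields in Section~\ref{sect:nf}.

\section{Generalities on the double planes}\label{sect:gen}

\subsection{Definitions}
The constructions in this section are defined over $\bQ$. We work over $\bC$ unless another field is specified, and often drop the subscript $b$.

Let $B^+\subset\bA^{28}$ be the open set where the sextic
$$C=\{F=0\}\subset\bP^2_x,\qquad F=f\circ q,$$
is smooth. Let $b\in B^+$. A common zero of the $q_i$ would be singular on $C$, so $q$ defines a finite morphism $\varphi:\bP^2_x\ra\bP^2_y$ of degree four. The cubic $E=\{f=0\}\subset \bP^2_y$ is smooth because $C=\varphi^{-1}(E)$ is. We write $h$ for the hyperplane class of $\bP^2_x$ and for its pull-back to the K3 surface $X$.

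For $p\in E$, let $L_p$ be the tangent line at $p$, with equation
$$\ell_p(y)=\sum_i\partial_if(p)\,y_i=0,$$
and let $C_p=\varphi^{-1}(L_p)$, a conic. Write $L_p\cdot E=2p+\tau(p)$. With a flex as origin, $\tau$ is multiplication by $-2$, so it is \'etale. Let $B\subset B^+$ be the open set where $C_p$ is smooth for all nine flexes $p$.

\begin{exam}\label{exam:hesse}
Consider the points
$$b_\beta=\big(y_1^3+y_2^3+y_3^3+\beta y_1y_2y_3,\ (x_1^2,x_2^2,x_3^2)\big).$$
The point $b_0$ gives the Fermat sextic, so $b_\beta\in B^+$ for small $\beta$. The flexes are the cyclic permutations of $(0:1:-\epsilon)$ with $\epsilon^3=1$, and the conic attached to this point is $-\beta\epsilon x_1^2+3x_2^2+3\epsilon^2x_3^2=0$. Thus $b_\beta\in B$ for small $\beta\neq0$.
\end{exam}

\subsection{A genus one fibration over the cubic}
Consider the ruled surface and the conic bundle
$$L=\{\ell_p(y)=0\}\subset E\times\bP^2_y,\qquad R=\{\ell_p(q(x))=0\}\subset E\times\bP^2_x.$$
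The projection $L\ra\bP^2_y$ is finite of degree six. It pulls $E$ back to $2\Sigma+\Sigma'$, where $\Sigma$ and $\Sigma'$ are the graphs of the identity and of $\tau$. Let $D,D'\subset R$ be the pull-backs of $\Sigma,\Sigma'$. Then $F|_R=s^2t$, where $s$ and $t$ define $D$ and $D'$. Here $t$ is a section of $\cN^{\otimes2}$, with $\cN=\cO_R(3h-D)$.

Let $S\ra R$ be the double cover $u^2=t$, with covering involution $\iota$. We have morphisms
$$g:S\ra E,\qquad \pi:S\ra X,$$
the second given by $w=su$; it is finite of degree six. If $s_p,t_p$ are linear forms with $f\equiv s_p^2t_p$ modulo $\ell_p$, the fiber of $g$ over $p$ is
\begin{equation}\label{eq:fiber}
G_p=\{\ell_p(q(x))=0,\ u^2=t_p(q(x))\}\subset\bP^3.
\end{equation}
Writing $G$ for the class of a fiber, we have
$$(\pi^*h)^2=12,\qquad \pi^*h\cdot G=4.$$

The surfaces $S_b$ form a flat projective family over $B^+$. The group $\GL_3\times\GL_3$ acts on $B^+$, preserving $B$, by
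\begin{equation}\label{eq:action}
(\gamma,\gamma')\cdot(f,q)=(f\circ\gamma'^{-1},\ \gamma'\circ q\circ\gamma^{-1}).
\end{equation}
This action lifts compatibly to the families of the $X_b$, $E_b$, and $S_b$, through $(x,w)\mapsto(\gamma x,w)$ and $p\mapsto\gamma'p$.

\begin{prop}\label{prop:S}
\
\begin{enumerate}
\item For $b\in B^+$, the surface $S$ has at worst isolated hypersurface singularities. The fibers of $g$ are reduced and connected, of arithmetic genus one.
\item For $b\in B$, the surface $S$ is smooth, $\cN$ is ample, and
$$K_S=g^*\cO_E(3),\qquad p_g(S)=\chi(\cO_S)=9,\qquad b_2(S)=110.$$
\item For $b$ in a dense Zariski open subset of $B$, each singular fiber is of type $I_1$, or of type $I_2$ with its nodes exchanged by $\iota$. For such $b$ the $j$-invariant of the fibers is non-constant.
\end{enumerate}
\end{prop}

\begin{proof}
Differentiating $\ell_p(y)$ along $E$ shows that $L\ra\bP^2_y$ is \'etale at $(p,y)$ unless $y=p$ or $p$ is a flex. Over its \'etale locus, $R$ is \'etale over $\bP^2_x$, hence smooth. If $\varphi(x)=p$, then $d(\ell_p\circ q)$ is a non-zero multiple of $dF$ at $x$, so $C_p$ is smooth at $x$ and $R$ is smooth at $(p,x)$. In particular no $C_p$ is a double line. So $R$ can be singular only at the nodes of the conics over the flexes.

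The branch curve $D'\simeq E\times_{\tau,E}C$ is \'etale over $C$. Being a smooth Cartier divisor, it avoids the singular points of $R$. Together with (\ref{eq:fiber}), this proves (1) and the smoothness in (2).

Let $e$ be the pull-back of $\cO_E(1)$. The surface $L$ parametrizes lines in the rank two bundle $\mathcal K=\ker(df:\cO_E^3\ra\cO_E(2))$. The section $\Sigma$ is the zero locus of $\cO_L(-1)\ra\mathcal K/\cO_E(-1)\simeq\cO_E(-1)$. Hence
$$D=2h-e,\qquad \cN=h+e,\qquad K_R=2e-h,$$
the last by adjunction. Thus $\cN$ is ample and $K_S=3e$. By relative duality $R^1g_*\cO_S=\cO_E(-3)$, so $h^1(\cO_S)=1$ and $p_g=\chi=9$. Noether's formula gives Euler number $108$, whence $b_2=110$.

For (3), fix $f$ and $p$. The linear map $q\mapsto(Q_1,Q_2)=(\ell_p\circ q,\,t_p\circ q)$ surjects onto the space of pairs of conics. Outside codimension two in that space, one of the following holds:
\begin{itemize}
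\item $Q_1$ is smooth and transverse to $Q_2$, and $G_p$ is smooth;
\item $Q_1$ is smooth and has just one tangency with $Q_2$, which is simple, and $G_p$ has type $I_1$;
\item $Q_1$ is a line pair transverse to $Q_2$, and $G_p$ has type $I_2$, with nodes the two points over the node of $Q_1$.
\end{itemize}
As $p$ moves in a curve, nothing else occurs for general $b$. Singular fibers exist since the Euler number is positive, and they are poles of $j$.
\end{proof}

\subsection{Sections and rational points}

\begin{prop}\label{prop:dense}
Let $k$ be a number field and $b\in B(k)$. Suppose that $g:S\ra E$ has a section over $k$ and that $E(k)$ is infinite. Then $X(k)$ is Zariski dense.
\end{prop}

\begin{proof}
Let $\sigma$ be the section. The fixed curve of $\iota$ is a divisor of the pull-back of $\cN$. It is therefore ample, and meets $\sigma$. It does not contain $\sigma$, since its components are \'etale covers of the genus ten curve $C$. Thus $\sigma$ and $\iota\sigma$ are distinct sections that meet.

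Take $\iota\sigma$ as origin. The fibration is relatively minimal, so its smooth locus is a separated group scheme over $E$. In characteristic zero its $n$-torsion is \'etale over $E$, so a torsion section meeting the zero section equals it. Hence $\sigma$ has infinite order. Its multiples are infinitely many distinct curves on $S$, each isomorphic to $E$ over $k$. So $S(k)$ is dense, and $\pi(S(k))$ is dense in $X$.
\end{proof}

\section{Examples with extra symmetry}\label{sect:ex}

Let $T=h^\perp\subset H^2(X,\bQ)$, a variation of Hodge structure of rank $21$ over $B^+$. Over $B$, let $H=H^2(S,\bQ)$, and let $H_\bZ\subset H$ be the unimodular lattice of integral classes. Identifying $T$ with $\pi^*T$ gives an orthogonal decomposition of polarizable variations
$$H=T\oplus W,\qquad W=\{\xi:\pi_*\xi\in\bQ h\},$$
with $\dim W=89$ and $h^{2,0}(W)=8$.

\subsection{Periods at the Fermat sextic}

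\begin{prop}\label{prop:rank1}
The period map of $T$ has rank ten on a dense Zariski open subset of $B^+$. For very general $b$, we have $\Pic(X_b)=\bZ h$.
\end{prop}

\begin{proof}
Put $\Omega=x_1\,dx_2\wedge dx_3-x_2\,dx_1\wedge dx_3+x_3\,dx_1\wedge dx_2$, so that $\omega=\Omega/w$ spans $T^{2,0}$. We compute in the de Rham cohomology of $\{w\ne0\}$, into which $T_\bC$ injects. The derivative of $\omega$ along the deformation $F+\varepsilon P$ is $-\frac12P\,\Omega/w^3$. By local Torelli, this identifies $T^{1,1}$ with the degree six part of the Jacobian ring of $F$. We also have the usual reduction of pole order modulo exact forms:
\begin{equation}\label{eq:reduce}
\frac{P\,\partial_iF\ \Omega}{w^5}\equiv\frac23\,\frac{\partial_iP\ \Omega}{w^3},\qquad \deg P=7.
\end{equation}

At $b_0$ the Jacobian ring is $\bC[x]/(x_1^5,x_2^5,x_3^5)$. In degree six it has a basis of monomials $x^a$, where $a$ is a permutation of
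$$(2,2,2),\quad(4,2,0),\quad(4,1,1),\quad(3,3,0),\quad(3,2,1).$$
The group $\mu_6^3\rtimes\mathfrak S_3$ fixes $b_0$, acting on $y$ through $y_i=x_i^2$. The classes $\omega$, $\bar\omega$, and $\omega_a=x^a\Omega/w^3$ form an eigenbasis of $T_\bC$ for $\mu_6^3$. Their characters are $(1,1,1)$, $(5,5,5)$, and $a+(1,1,1)$, which are pairwise distinct. So complex conjugation exchanges the lines spanned by $\omega_a$ and $\omega_{(4,4,4)-a}$.

Varying $f$ produces the seven monomials of types $(2,2,2)$ and $(4,2,0)$. Adding a multiple of $x_jx_k$ to $q_i$, with $i,j,k$ distinct, produces the three of type $(4,1,1)$. So the period map has rank at least ten at $b_0$, and hence on a Zariski open set. Counting nets of conics and cubic curves modulo $\operatorname{PGL}_3$ gives the upper bound $9+9-8=10$.

Let $T_0\subset T$ consist of the rational classes that remain of type $(1,1)$ near $b_0$. We must show that $T_0=0$. The space $T_{0,\bC}^\perp$ is stable under $\mu_6^3\rtimes\mathfrak S_3$ and under conjugation. It contains $\omega$ and all its derivatives along $B^+$. Therefore it contains $\bar\omega$ and the $\omega_a$ of the first four types, as $(3,3,0)$ is conjugate to $(1,1,4)$.

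For the last type, take
$$f=y_1^3+y_2^3+y_3^3+\lambda y_1y_2^2,\qquad q=(x_1^2,\ x_2^2+\mu x_1x_3,\ x_3^2).$$
At $\lambda=\mu=0$ we have
$$F_\lambda=x_1^2x_2^4,\qquad F_\mu=3x_1x_2^4x_3,\qquad F_{\lambda\mu}=2x_1^3x_2^2x_3.$$
Applying (\ref{eq:reduce}) with $i=2$ and $P=\frac16x_1^3x_2^3x_3$ gives
$$\nabla_\lambda\nabla_\mu\,\omega=\frac94\,\frac{x_1^3x_2^8x_3\,\Omega}{w^5}-\frac{x_1^3x_2^2x_3\,\Omega}{w^3}\equiv\Big(\frac34-1\Big)\omega_{(3,2,1)}.$$
So $T_{0,\bC}^\perp$ contains this type as well, and $T_0=0$.
\end{proof}

Let $B^\circ\subset B$ be a dense Zariski open set on which the period map of $T$ has rank ten and Proposition~\ref{prop:S}(3) holds.

\subsection{Classes of odd degree}

The Fermat sextic also shows that there is no topological obstruction to finding a section with class in $W$.

\begin{prop}\label{prop:odd}
For every $b\in B$, there is a class $\xi_0\in W\cap H_\bZ$ with $\xi_0\cdot G$ odd.
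\end{prop}

\begin{proof}
Since $B$ is connected, it suffices to treat one $b$.

We first show that $G$ and $\pi^*h$ are linearly independent in $H_\bZ/2H_\bZ$. If $\pi^*h+\epsilon G=2\eta$ with $\epsilon\in\{0,1\}$, then $\eta^2=3+2\epsilon$ and $K_S\cdot\eta=18$. This contradicts $\eta^2\equiv K_S\cdot\eta\pmod2$. If $G=2\eta$, then $\eta$ is the class of a line bundle with Euler characteristic $9$. By Serre duality, some effective divisor is numerically equivalent to $\frac12G$ or to $\frac{17}2G$. It is vertical of square zero. As the fibers are reduced, Zariski's lemma makes it a sum of whole fibers, which is impossible.

For $\xi\in H_2(S_b,\bZ)$, put
$$d(\xi)=g_*\xi\in H_2(E_b,\bZ)=\bZ,\qquad m(\xi)=\pi_*\xi\cdot h.$$
These make sense for all $b\in B^+$, and equal $\xi\cdot G$ and $\xi\cdot\pi^*h$ for $b\in B$. For $b\in B$, unimodularity now gives classes $\xi_1,\xi_2$ with
\begin{equation}\label{eq:parity}
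d(\xi_1)\text{ odd},\qquad d(\xi_2)\text{ even},\qquad m(\xi_2)\text{ odd}.
\end{equation}

Take a small disc in $B^+$ centered at $b_0$ whose other points lie in $B$, and let $b$ be one of those points. The specialization map
$$H_2(S_b,\bZ)\ra H_2(S_{b_0},\bZ)$$
is compatible with $g_*$ and $\pi_*$. It is surjective, because the singularities of $S_{b_0}$ are isolated hypersurface singularities, whose Milnor fibers are simply connected. So it suffices to find $\xi_0\in H_2(S_{b_0},\bZ)$ with $d(\xi_0)$ odd and $\pi_*\xi_0\in\bZ h$.

The group $\Gamma=\mu_3^3$ acts on $S_{b_0}$ and $X_{b_0}$, preserving $d$ and $m$. Specialize $\xi_1,\xi_2$ and replace each by the sum of its $27$ translates. They are then $\Gamma$-invariant and still satisfy (\ref{eq:parity}). By the list of characters above, $T_\bC^\Gamma$ is the line spanned by $\omega_{(2,2,2)}$. So $\Lambda=H_2(X_{b_0},\bZ)^\Gamma$ has rank two, and we have a quotient map
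$$\nu:\Lambda\ra\Lambda/\bZ h\simeq\bZ.$$
Put $\nu_i=\nu(\pi_*\xi_i)$. Since $h^2=2$, intersection with $h$ modulo $2$ factors through $\nu$. Hence $\nu_2$ is odd, and $\xi_0=\nu_2\xi_1-\nu_1\xi_2$ has the required properties.
\end{proof}

\subsection{The Hesse pencil}

\begin{prop}\label{prop:hesse}
If $W'\subset W$ is a subvariation of Hodge structure over $B$, then $h^{2,0}(W')$ equals $0$ or $8$.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive cube root of unity. Let $\cH\subset\SL_3(\bC)$ be the Heisenberg group, generated by $\diag(1,\zeta,\zeta^2)$ and the cyclic permutation matrix, and let $A\simeq(\bZ/3)^2$ be its quotient by the center. We use the following classical facts \cite[\S 3.1]{Dol}:
\begin{itemize}
\item the $\cH$-invariant cubic forms make up the Hesse pencil, and $A$ acts on each smooth member as the group of translations by $3$-torsion points;
\item the normalizer of $\cH$ in $\GL_3(\bC)$ induces $\SL_2(\bZ/3)$ on $A$, so it is transitive on the eight non-trivial characters.
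\end{itemize}

Let $B_\cH$ be the set of $(f,q)\in B$ such that $f$ is $\cH$-invariant and $q(\alpha x)=\bar\alpha\, q(x)$ for all $\alpha\in\cH$, where the bar denotes complex conjugation of matrices. It is Zariski open in a linear space, hence connected, and it is non-empty by Example~\ref{exam:hesse}.

For $b\in B_\cH$, the pairs $(\alpha,\bar\alpha)$ give an action of $A$ on $S$ and $X$ fixing $\omega=\Omega/w$. The divisor of $\pi^*\omega$ is $g^*\fd$, for an $A$-invariant effective divisor $\fd$ of degree nine on $E$. Thus $\fd$ is the pull-back of a point $o\in E/A$. Let $M_\chi$ be the degree zero line bundle on $E/A$ attached to a character $\chi$ of $A$. Then
$$H^0(S,K_S)\simeq H^0(E,\cO_E(\fd))=\bigoplus_\chi H^0(E/A,M_\chi(o))$$
is the regular representation. So $W^{2,0}$ contains each non-trivial character exactly once, and nothing else.

The group $\GL_3\times\GL_3$ is connected. Hence the isomorphisms on cohomology induced by (\ref{eq:action}) are parallel transports along paths in $B$, and they preserve $W'$. For $b\in B_\cH$, it follows that $W'^{2,0}$ is the sum of the eigenlines for some set of non-trivial characters. This set is independent of $b$, since $B_\cH$ is connected. If $\gamma$ normalizes $\cH$, then $(\gamma,\bar\gamma)$ preserves $B_\cH$ and conjugates the $A$-action by $\gamma$. So the set is stable under $\SL_2(\bZ/3)$, and has $0$ or $8$ elements.
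\end{proof}

\section{Monodromy}\label{sect:mon}

Consider a polarizable integral variation of Hodge structure over a smooth connected complex algebraic variety. Its {\em connected monodromy group} is the identity component of the Zariski closure of the monodromy. A point is {\em Hodge generic} if every rational Hodge tensor there remains Hodge nearby. Locally, the other points form a countable union of proper closed analytic subsets.

\begin{theo}[{\cite[\S 4]{Del}, \cite[\S 5, Th.~1]{An92}}]\label{theo:normal}
The connected monodromy group is semisimple, and it is a normal subgroup of the Mumford--Tate group at any Hodge generic point. If it is trivial, the period map is locally constant.
\end{theo}

Let $\bfG$ be the connected monodromy group of $H$ over $B$.

\begin{prop}\label{prop:product}
We have $\bfG=\SO(T)\times\bfG_W$ for a subgroup $\bfG_W\subset\SO(W)$.
\end{prop}

\begin{proof}
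Work at a Hodge generic point. By Proposition~\ref{prop:rank1}, $T$ is the transcendental cohomology of $X$. Zarhin \cite{Zar} shows that its Hodge endomorphisms form a number field $K$, and that its Hodge group is $\SO(T)$ if $K=\bQ$. The nearby periods lie in a fixed eigenspace of $K$, of dimension $21/[K:\bQ]$. Since the period map has generic rank ten, $K=\bQ$. As $\SO(T)$ is simple, Theorem~\ref{theo:normal} shows that $\bfG$ surjects onto $\SO(T)$.

Decompose the Lie algebra of $\bfG$ into ideals $\fg_1\oplus\fg_2$, where $\fg_2$ is the kernel of the action on $T$ and $\fg_1\simeq\mathfrak{so}(T)$. We must show that $W'=\fg_1W$ vanishes. The monodromy group and the Mumford--Tate group normalize $\bfG$ and preserve $T$ and $W$, so they normalize $\fg_1$. Hence $W'$ is a subvariation of Hodge structure, and $M=\Hom_{\fg_1}(T,W)$ is a Hodge substructure of $\Hom(T,W)$.

The only non-trivial irreducible representation of $\mathfrak{so}_{21}(\bC)$ of dimension at most $89$ is the standard one; the next has dimension $210$. So evaluation is an isomorphism of Hodge structures
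$$T\otimes M\simeq W',\qquad \dim M\le4.$$
Only the types $(2,0)$, $(1,1)$, $(0,2)$ occur in $W$, so $M$ has type $(0,0)$. Thus $h^{2,0}(W')=\dim M\le4$, and Proposition~\ref{prop:hesse} gives $M=0$.
\end{proof}

\section{Geometric case: Noether--Lefschetz loci}\label{sect:NL}

\begin{theo}\label{theo:complex}
Fix one of the following conditions:
\begin{enumerate}
\item $\Pic(X_b)=\bZ h$;
\item $\Pic(X_b)$ has rank two, contains a class of square $-2$, and contains no non-zero class of square $0$.
\end{enumerate}
The points $b\in B(\bC)$ for which this condition holds and $S_b\ra E_b$ has a section are dense in the Euclidean topology.
\end{theo}

To treat the two cases together, put $V=W$ in case (1) and $V=H$ in case (2). For $\xi\in V_\bC$ write $\xi=\xi_T+\xi_W$, so that $\xi_T=0$ in case (1). Let $r=h^{2,0}(V)$, which is $8$ or $9$.

\subsection{The infinitesimal criterion}

\begin{prop}\label{prop:green}
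For each $b\in B^\circ$, there is a real class $\xi\in V_b^{1,1}$ such that the map
$$\bar\nabla\xi:\cT_{B,b}\ra V_b^{0,2}$$
induced by the Gauss--Manin connection on the tangent space of $B$ is surjective.
\end{prop}

We first bound the kernel of contraction with a two-form. Superscripts $\pm$ denote eigenspaces of $\iota$.

\begin{lemm}\label{lemm:kernel}
Let $b\in B^\circ$. There is a finite set $\Xi\subset E$ with the following property. Let $\alpha\in H^0(S,K_S)$ be non-zero, with divisor $g^*\fd$, and let $n(\alpha)$ be the degree of the part of $\fd$ supported on $\Xi$. Then the kernel of
$$H^1(S,\cT_S)^+\ra H^1(S,\Omega^1_S),\qquad\theta\mapsto\theta\,\lrcorner\,\alpha,$$
has dimension at most $n(\alpha)$.
\end{lemm}

\begin{proof}
Since $S/\iota=R$ is a conic bundle, $\iota^*\alpha=-\alpha$. The exact sequence
$$0\ra\cT_S\stackrel{\lrcorner\,\alpha}{\longrightarrow}\Omega^1_S\ra\Omega^1_S|_{g^*\fd}\ra0$$
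shows that the kernel is a quotient of $H^0(\Omega^1_S|_{g^*\fd})^-$. Write $\fd=\sum m_p\,p$, and filter by powers of local parameters on $E$. The dimension of the kernel is then at most
$$\sum_p m_p\,c_p,\qquad c_p=\dim H^0(\Omega^1_S|_{G_p})^-.$$
It suffices to show that $c_p\le1$ for all $p$, and that $c_p=0$ for all but finitely many $p$.

As $G_p$ is reduced, its conormal sequence
$$0\ra\cO_{G_p}\ra\Omega^1_S|_{G_p}\ra\Omega^1_{G_p}\ra0$$
is exact. The generator of the first term comes from $E$ and is $\iota$-invariant. So $H^0(\Omega^1_S|_{G_p})^-$ is the kernel of the connecting map
$$H^0(\Omega^1_{G_p})^-\ra H^1(\cO_{G_p}).$$
If $G_p$ is smooth, the source is one-dimensional and this is the Kodaira--Spencer map. It is non-zero for all but finitely many $p$, since $j$ is non-constant. If $G_p$ is singular, its components are rational, so every section of $\Omega^1_{G_p}$ is torsion. The torsion has length one at each node. There is either one node, or two exchanged by $\iota$, so the source has dimension at most one.
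\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Let $\Theta\subset H^1(S,\cT_S)$ be the image of $\cT_{B,b}$ under the Kodaira--Spencer map. It lies in $H^1(S,\cT_S)^+$, because $\iota$ acts on the whole family. The differential of the period map of $T\subset H$ factors through $\Theta$, so $\dim\Theta\ge10$. By Lemma~\ref{lemm:kernel},
$$\dim(\Theta\,\lrcorner\,\alpha)\ge10-n(\alpha).$$

We have $\bP H^0(S,K_S)=|\cO_E(3)|\simeq\bP^8$. There are finitely many effective divisors of degree $n$ supported on $\Xi$. By Riemann--Roch on $E$, the locus of $[\alpha]$ with $n(\alpha)=n$ therefore has dimension at most $8-n$ for $n\le8$, and is finite for $n=9$. In every case its dimension is less than $10-n$. So the incidence variety
$$\{([\alpha],\xi)\in\bP^8\times H^{1,1}(S):\ \xi\perp\Theta\,\lrcorner\,\alpha\}$$
has dimension less than $h^{1,1}(S)$.

Real classes are Zariski dense in $H^{1,1}(S)$, so some real $\xi$ is not in the image of this variety. If $v\in\cT_{B,b}$ has Kodaira--Spencer class $\theta$, then
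$$(\bar\nabla_v\xi)\cdot\alpha=-\,\xi\cdot(\theta\,\lrcorner\,\alpha).$$
Thus no non-zero $\alpha$ annihilates the image of $\bar\nabla\xi$, and this image is all of $H^{0,2}$. The component of $\xi$ in $V$ has the required property.
\end{proof}

\subsection{Periods along the loci}\label{subsect:loci}

Fix a point $b\in B^\circ$ that is Hodge generic for $H$, a class $\xi$ as in Proposition~\ref{prop:green}, and a small ball $U\subset B^\circ$ around $b$. In case (2), surjectivity forces $\xi_T\neq0$. Trivialize the local systems over $U$, and write
$$\per:U\ra Q\subset\bP(T_\bC)$$
for the period map of $T$, where $Q$ is the quadric of isotropic lines.

Consider the total space of the Hodge bundle,
$$I=\{(b',\xi')\in U\times V_\bC:\ \xi'\in\Fil^1V_{b'}\}.$$
Surjectivity of $\bar\nabla\xi$ means that $I\ra V_\bC$ is a submersion at $(b,\xi)$. So a neighborhood of $(b,\xi)$ in $I$ is a product $O\times\Delta$ over an open set $O\subset V_\bC$, with $\Delta$ a ball. For $\xi'\in O$, let $Z(\xi')\subset U$ be the image of $\{\xi'\}\times\Delta$. It is a connected locally closed submanifold of codimension $r$, and it is open in the locus where $\xi'\in\Fil^1$. Along it, $\per$ takes values in $\bP(\xi_T'^{\perp})$. Here orthogonal complements are taken in $T_\bC$, so $\xi_T'^\perp=T_\bC$ in case (1).

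\begin{prop}\label{prop:span}
After shrinking $O$, the set $\per(Z(\xi'))$ spans $\xi_T'^\perp$ for every $\xi'\in O$.
\end{prop}

The proof uses the Ax--Schanuel theorem in the following form.

\begin{theo}[{\cite[Th.~1.1]{BaT}}]\label{theo:AS}
Let $N$ be a smooth connected complex algebraic variety carrying a polarized integral variation of Hodge structure, with connected monodromy group $\bfG_N$. Let $\check D$ be the $\bfG_N(\bC)$-orbit of the Hodge filtration at a point $z\in N$. Let $Z\subset N$ be an irreducible analytic germ at $z$, which the local period map sends into an irreducible algebraic subvariety $Y\subset\check D$. If
$$\codim_NZ<\codim_{\check D}Y,$$
then $Z$ is not Zariski dense in $N$.
\end{theo}

This is the cited theorem for the subvariety $N\times Y\subset N\times\check D$.

\begin{proof}[Proof of Proposition~\ref{prop:span}]
It suffices to treat $\xi'=\xi$. Indeed, the dimension of $\xi_T'^\perp$ is constant near $\xi$, and linear independence of the periods at finitely many fixed points of $\Delta$ is an open condition on $\xi'$.

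Put $Z=Z(\xi)$, and suppose that some $\eta\in T_\bC\setminus\bC\xi_T$ is orthogonal to $\per(Z)$. Let $N$ be the smooth locus of the Zariski closure of $Z$ in $B$. As $Z$ is a connected manifold, $N$ is irreducible, and every non-empty open subset of $Z\cap N$ is Zariski dense in $N$. Since $Z$ contains the Hodge generic point $b$, its very general point is Hodge generic in $B$. Choose such a point $z\in Z\cap N$. It is also Hodge generic for $H|_N$.

Let $\bfG_N\subset\bfG$ be the connected monodromy group of $H|_N$. By Theorem~\ref{theo:normal} it is normal in the Mumford--Tate group at $z$, hence in $\bfG$. The map $\per$ has rank $10>r$, so it is non-constant on $Z$ near $z$. Therefore $\bfG_N$ acts non-trivially on $T$. By Proposition~\ref{prop:product} and the simplicity of $\SO(T)$,
$$\bfG_N=\SO(T)\times\bfG',\qquad\check D=Q\times\check D',$$
where $\bfG'\subset\bfG_W$ and $\check D'$ is a homogeneous variety of filtrations on $W_\bC$.

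Let $Q_\xi=Q\cap\bP(\xi_T^\perp)$, and let $Y'\subset\check D'$ be the closed algebraic subset where $\xi_W\in\Fil^1$. Let $c$ be the codimension of $Q_\xi\times Y'$ in $\check D$ at the image of $z$. Near $z$, the set $Z$ is the full preimage of $Q_\xi\times Y'$ under the local period map of $N$. As $\check D$ is smooth,
$$\codim_NZ\le c.$$
On the other hand, $Q_\xi$ is an irreducible quadric spanning $\bP(\xi_T^\perp)$, so it is not contained in $\bP(\eta^\perp)$. The germ of $Z$ at $z$ maps into an irreducible component of $(Q_\xi\cap\bP(\eta^\perp))\times Y'$ through the image of $z$. Every such component has codimension at least $c+1$. By Theorem~\ref{theo:AS}, the germ is not Zariski dense in $N$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:complex}}

The Hodge generic points of $B^\circ$ are dense in $B(\bC)$, and $U$ is arbitrarily small. So it suffices to find one point of the required kind in $U$. We choose a rational class $\xi'\in O$ as follows.

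Take a rational class $\xi''\in W$ close to the real class $\xi_W$, and a large integer $n$ with $n\xi''\in H_\bZ$. With $\xi_0$ as in Proposition~\ref{prop:odd}, put
$$\xi'_W=\xi''+\frac1{2n}\,\xi_0.$$
Then $2n\xi'_W$ is integral and has odd intersection with $G$. In case (1), put $\xi'_T=0$.

In case (2), $\xi_T$ is a non-zero real primitive $(1,1)$-class on $X$, so it has negative square. Thus $\xi_T+\lambda h$ is isotropic for some real $\lambda>0$. Rational isotropic lines are dense among the real ones, so there is a primitive isotropic $v\in H^2(X,\bZ)$ whose line is close to that of $\xi_T+\lambda h$. The vector $v$ lies in a unimodular hyperbolic plane, whose complement contains a class $\delta_0$ of square $-2$. For large $m$, the class $\delta=\delta_0+mv$ satisfies $\delta^2=-2$ and $\delta\cdot h\ne0$, and its line is close to that of $v$. Let $\xi'_T$ be a rational multiple of the projection of $\delta$ to $T$, chosen close to $\xi_T$.

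By Proposition~\ref{prop:span}, each rational class in $T\setminus\bQ\xi'_T$ has type $(1,1)$ only on a proper closed analytic subset of $Z(\xi')$. So a very general $b'\in Z(\xi')$ satisfies
$$\Pic(X_{b'})\otimes\bQ=\bQ h+\bQ\xi'_T.$$
In case (1) this gives $\Pic(X_{b'})=\bZ h$. In case (2), $h$ and $\delta$ span a sublattice of finite index, with determinant $-((\delta\cdot h)^2+4)$. Since $(\delta\cdot h)^2+4$ is not a square, there is no non-zero isotropic class.

Finally, $2n\xi'_W$ is an integral $(1,1)$-class on $S_{b'}$. It is therefore the class of a line bundle of odd degree on the fibers of $g$. As $\pi^*h$ has degree four on the fibers, the generic fiber carries a line bundle of degree one. By Riemann--Roch it has a rational point, that is, $g$ has a section. \qed

\section{Number fields}\label{sect:nf}

We need Andr\'e's specialization theorem.

\begin{theo}[{\cite[Th.~5.2]{An96}, \cite[Th.~1.1]{MP}}]\label{theo:spec}
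Given a smooth proper family over an irreducible variety over $\Qbar$, there is a $\Qbar$-point of the base at which specialization from the geometric generic fiber is an isomorphism on N\'eron--Severi groups.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $P$ be a non-zero polynomial on $\bA^{28}$ with coefficients in $\Qbar$. Choose $b\in B(\bC)$ as in the corresponding case of Theorem~\ref{theo:complex}, with $P(b)\ne0$. There is a finitely generated $\Qbar$-algebra $\mathcal R\subset\bC$ such that $b\in B(\mathcal R)$, the element $P(b)$ is invertible in $\mathcal R$, and the section of $S_b\ra E_b$ is defined over $\mathcal R$.

Apply Theorem~\ref{theo:spec} to the family of K3 surfaces over $\Spec\mathcal R$. We obtain $b'\in B(\Qbar)$ such that $P(b')\neq0$, the fibration $S_{b'}\ra E_{b'}$ has a section, and $X_{b'}$ has the same Picard lattice as $X_b$. In case (2), $X_{b'}$ has no genus one fibration because there is no non-zero isotropic class. Its automorphism group is finite because its Picard lattice has rank two and represents $-2$ \cite[\S 7]{PSS}.

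Choose a number field $k$ over which $b'$, the section, and a point of $E_{b'}$ are defined. After enlarging $k$, the elliptic curve $E_{b'}$ has a $k$-point of infinite order. By Proposition~\ref{prop:dense}, $X_{b'}(k)$ is Zariski dense. As $P$ was arbitrary, such points $b'$ are Zariski dense in $\bA^{28}$.
\end{proof}

The argument gives no control over $k$, and it says nothing about those $b$ for which $g$ has no section.

\begin{ques}
Is there an example of geometric Picard rank one over $\bQ$? Are rational points potentially dense on $X_b$ for every $b\in B(\Qbar)$?
\end{ques}

These surfaces also provide a test, in Picard rank one, for a twisted form of the density question of \cite{HT17}. Over $\Qbar$, write $f(y)=\det(\sum y_ir_i)$ for ternary quadratic forms $r_i$, and put $f'(y)=\det(\sum y_iq_i)$. The two discriminant curves of the divisor
$$\Big\{\sum_i q_i(x)\,r_i(z)=0\Big\}\subset\bP^2\times\bP^2$$
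are the sextics $f\circ q$ and $f'\circ r$. When both are smooth, the construction of \cite{ADPZ} gives a twisted derived equivalence between $X_{(f,q)}$ and $X_{(f',r)}$.

\begin{ques}
If $S_{(f,q)}\ra E$ has a section, are rational points on $X_{(f',r)}$ potentially dense?
\end{ques}

\end{document}
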